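\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\renewcommand{\d}{\,\mathrm{d}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Quasistatic crack growth from undamped elastodynamics]{On the approximation of quasistatic crack growth by undamped elastodynamics in an infinite body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the slow-loading limit of a finite straight crack in an infinite elastic body under antiplane shear. The displacement solves the wave equation without any damping, and both tips obey the dynamic Griffith criterion. With no monotonicity assumption on the toughness, we prove that dynamic evolutions converge, up to subsequences, to a quasistatic one. Unstable configurations are crossed by dynamic transitions at frozen load, and the energy lost in these jumps is exactly the energy left in the waves. The proof rests on an integral equation for the crack opening which is a contraction, with constant $4/\pi-1$, however the tips move.
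\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Quasistatic Griffith theory assumes that a slowly loaded cracked body is always in equilibrium. It is a basic question whether this follows from elastodynamics, all the more so because a crack can become unstable and run at a speed comparable with that of the waves, however slow the loading is.

Limits of vanishing inertia have been justified with the help of viscosity in plasticity \cite{DMS}, in damage \cite{LRTT} and for nonconvex energies in finite dimension \cite{Ago,SS}. For finite-dimensional systems with dry friction, see \cite{GR,RSS}. For Griffith's criterion the published results concern the one-dimensional peeling test. There Lazzaroni and Nardini \cite{LN} showed that the undamped limit need not be quasistatic, and Riva \cite{Riva} proved that it is quasistatic once friction is added, under a monotonicity condition on the toughness. For two-dimensional cracks, quasistatic evolutions with jumps have been derived from viscous regularisations without inertia \cite{TZ,KMZ}. On the dynamic side, the wave equation with a prescribed growing crack is studied in \cite{DML,DMLuc,CLT}, and evolutions satisfying a weak maximal dissipation condition are constructed in \cite{DMLT}. We know of no published theorem that connects the dynamic and the quasistatic Griffith criteria for a two-dimensional crack. In this paper we prove one, and we do so without damping.

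We take Griffith's original geometry in antiplane shear: an infinite body with the crack $(a(\tau),b(\tau))\times\{0\}$ at time $\tau$. The faces of the crack carry opposite tractions which vary on the slow time $t=\eps\tau$. The displacement is odd in $y$, and in the half-plane $\HH=\{(x,y)\mid y>0\}$ it solves
\begin{equation}\label{problem}
\begin{cases}
u_{\tau\tau}-\Delta u=0&\text{in }\HH,\\
-u_y=p(\eps\tau,x)&\text{for }y=0,\ x\in(a(\tau),b(\tau)),\\
u=0&\text{for }y=0,\ x\notin(a(\tau),b(\tau)),\\
u=0,\quad (a,b)=(a_0,b_0)&\text{for }\tau\le0.
\end{cases}
\end{equation}
Each tip moves according to the dynamic Griffith criterion \eqref{Griffith}, with a toughness $\kappa(x)$. All energies, including the toughness, refer to the upper half of the body.

Our main result, Theorem~\ref{main}, describes the limit $\eps\to0$. Up to subsequences, the crack converges to an evolution which satisfies the static Griffith criterion except along countably many transitions. Each transition is a solution of the dynamic problem at frozen load, defined for all times and joining two stable cracks. In a symmetric stable regime, which includes examples with constant toughness, the whole family converges to the explicit classical solution.

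The strategy comes from \cite{Riva}. There the distance from the instantaneous equilibrium is bounded by the convolution of a decaying kernel with the speed of the front and with loading terms. Irreversibility controls that speed in $L^1$, so the system is close to equilibrium for most of the time, and an initial jump is then described through the unrescaled problem. In \cite{Riva} the decay is produced by friction. Here it must be produced by radiation, although waves keep bouncing between two tips whose motion is unknown.

To obtain the decay we use the cancellation of areas that Evvard \cite{Evv} introduced for supersonic wings and Kostrov \cite{Kos} applied to cracks. The equation of motion \eqref{ode} of a tip is due to Kostrov and Eshelby \cite{Kos,Esh}; see \cite{Fre,LW} for the classical theory and for interacting tips. We apply the cancellation at both tips at once and write the remainder in terms of the opening. The resulting equation turns out to be a contraction, uniformly in time and in the motion of the tips. We have not seen this property elsewhere.

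Section~\ref{s1} contains the integral equation, the energy balance and the well-posedness of the dynamic problem. Section~\ref{s2} introduces quasistatic evolutions. The decay estimate is proved in Section~\ref{s3}, and the limit is taken in Section~\ref{s4}.

\section*{Notations}

We fix $a_0<b_0$ and set $\ell_0=b_0-a_0$. A \emph{crack} is a pair $z=(a,b)$ with $a\le a_0$ and $b\ge b_0$, identified with the interval $(a,b)$. We write $z_0=(a_0,b_0)$ and
\[
\ell=|z|=b-a,\qquad h_z(x)=2\sqrt{(b-x)_+(x-a)_+}.
\]
The superscripts $+$ and $-$ refer to the right and to the left tip. Thus $\kappa^+=\kappa(b)$ and $\kappa^-=\kappa(a)$. The toughness $\kappa\colon\R\to(0,+\infty)$ is always locally Lipschitz.

For a bounded function $q=q(x)$, the static potential energy is
\[
I[q,z]=\min\Big\{\frac12\int_\HH|\nabla v|^2-\int_a^bq\,v(\cdot,0)\ \Big|\ \nabla v\in L^2(\HH),\ v(\cdot,0)=0\text{ outside }z\Big\}.
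\]
By the Sobolev inequality and scaling, every competitor satisfies
\begin{equation}\label{sob}
\|v(\cdot,0)\|_{L^4(\R)}\le C\ell^{1/4}\|\nabla v\|_{L^2(\HH)}.
\end{equation}
The trace $\bar w=\bar w[q,z]$ of the minimiser solves $|\partial_x|\bar w=q$ in $z$, and $I=-\frac12\int q\bar w$. We use the classical Green function of an interval (see \cite{Buc}): for $x\in z$,
\[
\bar w(x)=\frac1\pi\int_a^b\log\Big|\frac{\sqrt\theta+1}{\sqrt\theta-1}\Big|\,q(x')\d x',\qquad\theta=\frac{(x-a)(b-x')}{(x'-a)(b-x)}.
\]
One has $\bar w[1,z]=h_z/2$. The kernel is positive and increases with $z$. Hence, for $z'\subset z$,
\begin{equation}\label{comp}
\big|\bar w[q,z]-\bar w[q',z']\big|\le\tfrac12\|q\|_\infty(h_z-h_{z'})+\tfrac12\|q-q'\|_\infty h_z.
\end{equation}
The static energy release rates are $\bar G^+=\frac\pi8\lim_{x\uparrow b}\bar w^2/(b-x)$ and $\bar G^-=\frac\pi8\lim_{x\downarrow a}\bar w^2/(x-a)$. For continuous $q$ the formula for $\bar w$ gives
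\begin{equation}\label{irwin}
\bar G^\pm[q,z]=\frac1{2\pi\ell}\Big(\int_a^bq(x)\Big(\frac{x-a}{b-x}\Big)^{\pm1/2}\d x\Big)^2,\qquad\partial_bI=-\bar G^+,\quad\partial_aI=\bar G^-.
\end{equation}

A \emph{load} is a function $q(\tau,x)$ which is bounded and Lipschitz on $(-\infty,T]\times\R$ for every $T$. A \emph{crack motion} is a family of cracks $z(\tau)$, $\tau\in\R$, such that $-a$ and $b$ are nondecreasing and have Lipschitz constant smaller than $1$ on every $(-\infty,T]$. The speeds of the tips are $v^+=\dot b$ and $v^-=-\dot a$, and $\mc C=\{(\tau,x)\mid x\in z(\tau)\}$.

A point $P=(\tau,x)$ has characteristic coordinates $\alpha=\tau-x$ and $\beta=\tau+x$. We denote by
\[
P[r,s]=\Big(\tau-\frac{r+s}2,\ x+\frac{r-s}2\Big)
\]
the point with coordinates $(\alpha-r,\beta-s)$. For $P\in\overline{\mc C}$ let $\xi,\eta\ge0$ be such that $P[\xi,0]$ lies on the right tip and $P[0,\eta]$ on the left tip. The crack seen from $P$ along the backward rays is
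\[
z_P=(x-\eta/2,\ x+\xi/2).
\]
We put $h(P)=\sqrt{\xi\eta}=h_{z_P}(x)$ on $\overline{\mc C}$ and $h=0$ elsewhere. Since the tips are monotone and subsonic, the following facts hold.
\begin{itemize}
\item[(G1)] $2\ell_0\le\xi+\eta\le2\ell(\tau)$.
\item[(G2)] $P[r,s]\in\mc C$ if $0\le r<\xi$ and $0\le s<\eta$. Moreover $P[r,0]\notin\mc C$ for $r\ge\xi$, and $P[0,s]\notin\mc C$ for $s\ge\eta$.
\item[(G3)] If $r,s\ge0$ and $P'=P[r,s]\in\overline{\mc C}$, then $z_{P'}\subset z_P$.
\end{itemize}
Double integrals in $(r,s)$ without limits are taken over $(0,+\infty)^2$.

\section{Dynamic evolutions}\label{s1}

\subsection{An equation for the opening}
For $\xi>0$ consider the probability density $\nu_\xi(r)=\frac{\sqrt\xi}{\pi\sqrt r\,(\xi+r)}$ on $(0,+\infty)$, and the operators
\[
A_\xi f(P)=\int_0^\infty\nu_\xi(r)f(P[\xi+r,0])\d r,\qquad B_\eta f(P)=\int_0^\infty\nu_\eta(s)f(P[0,\eta+s])\d s.
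\]

\begin{lemma}\label{rect}
Let $\sigma$ be continuous on $\R^2$. Assume that it vanishes for $\tau$ near $-\infty$, or that $|\sigma|\le Ce^{\gamma\tau}$ for some $\gamma>0$. Set
\begin{equation}\label{poisson}
f(P)=\frac1{2\pi}\iint\frac{\sigma(P[r,s])}{\sqrt{rs}}\d r\d s.
\end{equation}
Then, for all $\xi,\eta>0$,
\begin{equation}\label{rectid}
(1-A_\xi)(1-B_\eta)f(P)=\frac1{2\pi}\int_0^\eta\!\!\int_0^\xi\frac{\sigma(P[r,s])}{\sqrt{rs}}\d r\d s.
\end{equation}
\end{lemma}

\begin{proof}
For $c>0$ one has $\int_0^c\nu_\xi(r)(c-r)^{-1/2}\d r=(\xi+c)^{-1/2}$. By Fubini's theorem, $A_\xi f$ is therefore the part of the integral \eqref{poisson} where $r>\xi$. The operator $B_\eta$ acts in the same way on the variable $s$.
\end{proof}

We shall apply \eqref{rectid} to the opening $w=u|_{y=0}$, with $\xi=\xi(P)$ and $\eta=\eta(P)$. By (G2) the terms $A_\xi w$ and $B_\eta w$ vanish, and the traction on the rectangle is the load. Dividing by $h(P)$ leads to the following equation for $w=hW$, extended by zero outside $\mc C$:
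\begin{equation}\label{R}
W(P)=F(P)-\iint N_P(r,s)\,w(P')\d r\d s,\qquad P\in\overline{\mc C}.
\end{equation}
Here $P'=(\tau',x')=P[\xi+r,\eta+s]$ and
\[
F(P)=\frac1{2\pi}\int_0^1\!\!\int_0^1\frac{q(P[\xi r,\eta s])}{\sqrt{rs}}\d r\d s,\qquad N_P(r,s)=\frac1{\pi^2\sqrt{rs}\,(\xi+r)(\eta+s)}.
\]
We first study \eqref{R} on its own.

\begin{lemma}\label{kernel}
Let $P\in\overline{\mc C}$ and $\ell(\tau)\le L$.
\begin{itemize}
\item[(i)] One has $h(P')\le h_{z_P}(x')\le L$ and $N_P\,h_{z_P}(x')^{1/2}\le g(r,s)$. The function $g$ depends only on $\ell_0$ and $L$, and $(1+r+s)g$ is integrable.
\item[(ii)] If $z$ and $q$ do not depend on $\tau$, then $\bar w[q,z]/h_z$ extends continuously to $[a,b]$ and solves \eqref{R}.
\item[(iii)] For every crack motion, $\displaystyle\iint N_P\,h_{z_P}(x')\d r\d s=\frac4\pi-1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first inequality follows from (G3). Moreover
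\[
h_{z_P}(x')^2=(\eta+s-r)_+(\xi+r-s)_+\le\min\{L^2,(\xi+r)(\eta+s)\}.
\]
Suppose that this quantity is positive, and let $m=\max\{r,s\}$. Then $|r-s|\le2L$, both $\xi+r$ and $\eta+s$ are at least $m$, and one of them is at least $\ell_0$ by (G1). So we can take
\[
g=C(rs)^{-1/2}m^{-3/4}(1+m)^{-5/4}\chi_{\{|r-s|\le2L\}}.
\]

(ii) Let $\omega$ be a mollification of $\bar w$, and let $\sigma=e^{\gamma\tau}(\gamma^2-\partial_x^2)^{1/2}\omega$ with $\gamma>0$. A computation on the exponentials $e^{ikx}$ shows that \eqref{poisson} gives $f=e^{\gamma\tau}\omega$. Letting $\gamma\to0$ in \eqref{rectid}, we obtain that identity for $f=\omega$ and $\sigma=|\partial_x|\omega$.

Now take $P\in\mc C$ and sides $\xi'<\xi(P)$, $\eta'<\eta(P)$. The closed rectangle lies in $\mc C$, where $|\partial_x|\bar w=q$. We remove the mollification and then let $\xi'\to\xi(P)$, $\eta'\to\eta(P)$. By (G2) this proves \eqref{R} in $\mc C$. Since $|\bar w|\le\frac12\|q\|_\infty h_z$, the right-hand side of \eqref{R} is continuous up to the tips by (i) and dominated convergence.

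(iii) The integral depends only on $\xi$ and $\eta$. Apply (ii) to the fixed crack $z_P$ with $q=1$, for which $W=1/2$ and $F=2/\pi$.
\end{proof}

\begin{prop}\label{contraction}
For every crack motion and every load, \eqref{R} has exactly one solution $W$ which is continuous on $\overline{\mc C}$ and bounded on each set $\{\tau\le T\}$. It satisfies
\begin{equation}\label{Wbound}
|W(\tau,x)|\le\frac1{\pi-2}\sup_{(-\infty,\tau]\times\R}|q|.
\end{equation}
Suppose that $z_n\to z$ and $q_n\to q$ locally uniformly, and that the $q_n$ are equibounded on each $(-\infty,T]\times\R$. Then $W_n(P_n)\to W(P)$ whenever $P_n\in\overline{\mc C_n}$ and $P_n\to P$.
\end{prop}

\begin{proof}
By Lemma~\ref{kernel}, the operator $W\mapsto\iint N_P\,(hW)(P')$ preserves continuity. Its norm on bounded functions on $\overline{\mc C}\cap\{\tau\le T\}$ is at most $4/\pi-1<1$. Since $|F|\le\frac2\pi\sup|q|$, the Neumann series gives existence, uniqueness and \eqref{Wbound}.

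The functions $\xi$ and $\eta$ depend continuously on $P$ and on the motion. Hence the last assertion holds for each term of the series, by induction and dominated convergence with Lemma~\ref{kernel}(i). The series converges uniformly in $n$, which concludes the proof.
\end{proof}

Let now $q$ vanish for $\tau\le0$. A \emph{weak solution} for the motion $z$ and the load $q$ is a function $u$ with the following properties. It belongs to $H^1((-\infty,T)\times\HH)$ for every $T$ and vanishes for $\tau<0$. Its trace $w$ on $\{y=0\}$ vanishes outside $\mc C$. Finally,
\[
\int_\R\int_\HH(\nabla u\cdot\nabla\psi-u_\tau\psi_\tau)=\int_{\R^2}q\,\psi|_{y=0}
\]
for all $\psi\in C_c^\infty(\R\times\overline\HH)$ whose support meets $\{y=0\}$ only inside $\mc C$. Green's formula defines the traction $\sigma=-u_y|_{y=0}$ as a distribution on $\R^2$, and $\sigma=q$ in $\mc C$.

\begin{thm}[\textbf{Representation}]\label{repr}
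There is exactly one weak solution. Its trace is $w=hW$, with $W$ given by Proposition~\ref{contraction}.
\end{thm}

\begin{proof}
For existence, replace $z(\tau)$ by $z(\lfloor n\tau\rfloor/n)$ and solve the wave equation with a fixed crack on each time step. Since the cracks increase, the final state of one step is admissible for the next. The energy identity and \eqref{sob} bound these solutions in $H^1((-\infty,T)\times\HH)$, uniformly in $n$. Any weak limit is a weak solution.

Let $u$ be any weak solution, and let $u_\delta$ be its mollification in $(\tau,x)$. By the equation, $u_\delta$ is smooth up to $y=0$. Poisson's formula, applied to the even extension of $u_\delta$, shows that $w_\delta$ is given by \eqref{poisson} with density $\sigma_\delta$. So \eqref{rectid} holds for $w_\delta$ and $\sigma_\delta$.

By the trace theorem $w\in H^{1/2}_{\rm loc}\subset L^4_{\rm loc}$. Along a subsequence, $w_\delta\to w$ almost everywhere, in $L^4_{\rm loc}(\R^2)$, and in $L^4_{\rm loc}$ of almost every characteristic line. The kernel of $A_{\xi'}$ belongs to $L^{4/3}$ and depends continuously on $\xi'>0$ in that space. We can therefore pass to the limit, first in $\delta$ and then in the sides of the rectangle. For a.e. $P\in\mc C$ we obtain
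\begin{equation}\label{rectw}
(1-A_{\xi'})(1-B_{\eta'})w(P)=\frac1{2\pi}\int_0^{\eta'}\!\!\int_0^{\xi'}\frac{q(P[r,s])}{\sqrt{rs}}\d r\d s
\end{equation}
for all $0<\xi'\le\xi(P)$ and $0<\eta'\le\eta(P)$.

By (G2), $w/h$ solves \eqref{R} almost everywhere. By (G1), the integral in \eqref{R} involves only times $\tau'\le\tau-\ell_0$. Induction on strips of height $\ell_0$ then gives $w=hW$ a.e. Finally, the trace determines $u$, by the energy identity for $u_\delta$.
\end{proof}

\subsection{Energy balance}
For a solution of \eqref{R} we define the energy release rates at rest by
\[
G_0^+(\tau)=\frac\pi4\,\eta W^2\Big|_{(\tau,b(\tau))},\qquad G_0^-(\tau)=\frac\pi4\,\xi W^2\Big|_{(\tau,a(\tau))}.
\]
They are continuous, and they equal $\bar G^\pm$ in the static case. The dynamic energy release rates are
\[
G^\pm=\sqrt{\frac{1-v^\pm}{1+v^\pm}}\;G_0^\pm.
\]
This agrees with the usual definition \cite{Fre}. Indeed, if $b$ is differentiable at $\tau$, then $\xi\sim2(b-x)/(1+v^+)$ as $x\uparrow b$. Thus $w/\sqrt{b-x}$ has a limit $k$, and $G^+=\frac\pi8\sqrt{1-(v^+)^2}\,k^2$.

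In the rest of this section $q$ vanishes for $\tau\le0$. We work at the right tip; the left one is symmetric. Let $\beta^\pm(\alpha)$ be the values of $\beta$ at which the line $\alpha=\text{const}$ meets the two tips. For $\eta=\beta-\beta^-(\alpha)>0$ and $P=(\alpha,\beta)$, not necessarily in $\mc C$, set
\begin{equation}\label{Phi}
\Phi(\alpha,\beta)=\frac{\sqrt\eta}\pi\int_0^1\frac{q(P[0,\eta s])}{\sqrt s}\d s-\frac{\sqrt\eta}{\pi^2}\iint\frac{w(P[r,\eta+s])}{r^{3/2}s^{1/2}(\eta+s)}\d r\d s.
\end{equation}
By \eqref{Wbound} and the monotonicity of $a$, we have, locally uniformly,
\begin{equation}\label{corner}
|w(P[\xi'+r,\eta+s])|\le C\sqrt{(\xi'+r-s)_+}\qquad\text{for }\xi'\ge0.
\end{equation}
The second integral in \eqref{Phi} runs over a bounded set, so it converges, and $\Phi$ is continuous. The point $P[r,\eta+s]$ has coordinates $(\alpha-r,\beta^-(\alpha)-s)$, which do not depend on $\beta$. Hence $\Phi$ is Lipschitz in $\beta$ on $\{\eta\ge\ell_0\}$, locally uniformly in $(\alpha,\beta)$. Setting $\xi=0$ in \eqref{R} gives
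\begin{equation}\label{Phistar}
\Phi_*(\alpha):=\Phi(\alpha,\beta^+(\alpha))=\sqrt\eta\,W\ \text{ at the right tip},\qquad G_0^+=\frac\pi4\Phi_*^2.
\end{equation}

\begin{lemma}\label{traction}
Near the right tip $\sigma$ is a locally integrable function, and there is $\varrho\in L^2_{\rm loc}(\R)$ such that
\[
\big|\sigma+\Phi_*(\alpha)\,(\beta-\beta^+(\alpha))_+^{-1/2}\big|\le\varrho(\alpha).
\]
\end{lemma}

\begin{proof}
Let $D_\alpha$ be the inverse of convolution with $(\pi\alpha)_+^{-1/2}$, and define $D_\beta$ in the same way. Formula \eqref{poisson} reads $\sigma=2D_\beta\varphi$ with $\varphi=D_\alpha w$. Since $w\in H^{1/2}_{\rm loc}$, we have $\varphi\in L^2_{\rm loc}$. Also $\varphi=0$ for $\beta>\beta^+(\alpha)$, because $w$ vanishes on the backward rays $\beta=\text{const}$ issuing from those points.

By the computation in Lemma~\ref{rect},
\[
\frac{(1-A_{\xi'})w(P)}{\sqrt{\xi'}}=\frac1{\sqrt{\pi\xi'}}\int_0^{\xi'}\frac{\varphi(P[r,0])}{\sqrt r}\d r\longrightarrow\frac2{\sqrt\pi}\varphi\qquad\text{in }L^2_{\rm loc}\text{ as }\xi'\to0.
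\]
On the other hand, take $\eta'=\eta(P)$ in \eqref{rectw}, so that $B_{\eta'}w(P)=0$. By \eqref{corner} and dominated convergence, the same quotient tends to $\Phi$ in $\mc C$. Thus $\varphi=\frac{\sqrt\pi}2\Phi$ in $\mc C$.

For a.e. $\alpha$, the function $\varphi+\frac{\sqrt\pi}2\Phi_*\chi_{\{\beta>\beta^+\}}$ is therefore Lipschitz in $\beta$ on $[\beta^+-\ell_0,+\infty)$. Near $\beta^+$ its half derivative is bounded by $C(1+\int|\varphi(\alpha,\beta')|\d\beta')$, which is locally square integrable in $\alpha$. We conclude because $D_\beta\chi_{\{\beta>\beta^+\}}=(\pi(\beta-\beta^+))_+^{-1/2}$.
\end{proof}

\begin{prop}\label{balance}
Let $E(\tau)=\frac12\int_\HH(u_\tau^2+|\nabla u|^2)$. For a.e. $\tau>0$,
\begin{equation}\label{eb}
E(\tau)+\int_0^\tau(G^+v^++G^-v^-)=\int_\R q(\tau)w(\tau)\d x-\int_0^\tau\!\!\int_\R q_\tau w.
\end{equation}
\end{prop}

We identify $E$ with the continuous function defined by \eqref{eb}. The limit computed below is the tip integral of Atkinson and Eshelby \cite{AE}.

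\begin{proof}
Let $\zeta\in C_c^\infty(\R)$, let $H>0$ be small, and set $\psi=\zeta(\tau)\frac{u(\tau+H)-u(\tau-H)}{2H}$. The trace of $\psi$ is continuous. By Lemma~\ref{traction}, $\sigma$ is integrable near its support. Mollification in $(\tau,x)$ therefore gives
\begin{equation}\label{green}
\int_\R\int_\HH(\nabla u\cdot\nabla\psi-u_\tau\psi_\tau)=\int_{\R^2}q\,\psi|_{y=0}+\int_{\R^2}(\sigma-q)\,\psi|_{y=0}.
\end{equation}
Put $M(\tau,\tau')=\int_\HH(\nabla u(\tau)\cdot\nabla u(\tau')-u_\tau(\tau)u_\tau(\tau'))$. By the symmetry of $M$, the left-hand side equals
\[
\int_\R M(\tau,\tau+H)\frac{\zeta(\tau)-\zeta(\tau+H)}{2H}\d\tau-\int_\R\dot\zeta\int_\HH u_\tau\frac{u(\tau+H)-u(\tau-H)}{2H}.
\]
This tends to $-\int\dot\zeta E$ as $H\to0$. The first term on the right of \eqref{green} tends to $-\int(\zeta q)_\tau w$.

In the last term of \eqref{green} only $w(\tau+H)$ contributes, and only between the old and the new positions of each tip. At the right tip we find
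\[
\int_\R\frac{\zeta(\tau)}{2H}\int_{b(\tau)}^{b(\tau+H)}(\sigma-q)(\tau,x)\,w(\tau+H,x)\d x\d\tau.
\]
Here $|w|\le C\sqrt H$, so $q$ and the remainder in Lemma~\ref{traction} contribute $O(\sqrt H)$. For the singular part write $x=b(\tau)+H\lambda$, with $0<\lambda<1$. We have $\beta-\beta^+\ge2H\lambda$, so the integrand in $(\tau,\lambda)$ is dominated by $C\lambda^{-1/2}$. If $b$ is differentiable at $\tau$, with $v=\dot b(\tau)$, then for $0<\lambda<v$
\[
\beta-\beta^+(\alpha)\sim\frac{2H\lambda}{1-v},\qquad\xi(\tau+H,x)\sim\frac{2H(v-\lambda)}{1+v}.
\]
The values $\lambda>v$ do not occur in the limit. By \eqref{Phistar}, the inner integral divided by $2H$ tends to
\[
-\frac{\Phi_*^2}2\sqrt{\frac{1-v}{1+v}}\int_0^v\sqrt{\frac{v-\lambda}\lambda}\d\lambda=-G^+v.
\]
The left tip gives $-G^-v^-$. This proves the derivative of \eqref{eb} in the sense of distributions. All the terms vanish for $\tau<0$, so \eqref{eb} follows.
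\end{proof}

\subsection{Griffith's criterion}
The tips are required to satisfy
\begin{equation}\label{Griffith}
0\le v^\pm<1,\qquad G^\pm\le\kappa^\pm,\qquad(G^\pm-\kappa^\pm)v^\pm=0\qquad\text{for a.e. }\tau.
\end{equation}
Distinguishing the cases $G_0^\pm\le\kappa^\pm$ and $G_0^\pm>\kappa^\pm$, we see that \eqref{Griffith} is equivalent to
\begin{equation}\label{ode}
v^\pm=\frac{\big((G_0^\pm)^2-(\kappa^\pm)^2\big)_+}{(G_0^\pm)^2+(\kappa^\pm)^2}.
\end{equation}
In particular the tips are of class $C^1$. The integral on the left of \eqref{eb} becomes the fracture energy
\[
\mc K(z(\tau)),\qquad\text{where }\ \mc K(z)=\int_a^{a_0}\kappa+\int_{b_0}^b\kappa.
\]

\begin{thm}[\textbf{Existence and uniqueness}]\label{exuniq}
Let the load $q$ vanish for $\tau\le0$. There is exactly one crack motion, equal to $z_0$ for $\tau\le0$, which together with its weak solution satisfies \eqref{Griffith}.
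\end{thm}

\begin{proof}
We follow Kostrov's method of steps. Suppose that the motion is known up to a time $T\ge0$. Then \eqref{Phi} determines $\Phi(\alpha,\cdot)$ for all $\alpha\le T-a(T)$. Up to time $T+\ell_0$, any continuation of the right tip has $\alpha\le T+\ell_0-b(T)\le T-a(T)$ and $\eta\ge2\ell_0$. Since $\dot\beta^+=(1+v^+)/(1-v^+)$, equation \eqref{ode} becomes
\[
\frac{\d\beta^+}{\d\alpha}=\max\bigg\{1,\ \Big(\frac{\pi\,\Phi(\alpha,\beta^+)^2}{4\,\kappa((\beta^+-\alpha)/2)}\Big)^2\bigg\}.
\]
The right-hand side is continuous, and locally Lipschitz in $\beta^+$. As long as $\tau\le T+\ell_0$, the point $(\alpha,\beta^+)$ stays in a compact set. So there is a unique solution up to that time, and its speed is bounded away from $1$. The same holds for the left tip, and we iterate.
\end{proof}

\section{Quasistatic evolutions}\label{s2}

From now on we assume:
\begin{itemize}
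\item[(H)] $p$ is a load which vanishes for $t\le0$ and is of class $C^1$ on $[0,+\infty)\times\R$.
\end{itemize}
The total static energy is $\mc F(t,z)=I[p(t),z]+\mc K(z)$. A crack $z$ is \emph{stable} at time $t$ if $\bar G^\pm[p(t),z]\le\kappa^\pm$ at both tips.

\begin{defi}\label{transition}
A \textbf{complete solution} at time $t$ is a bounded crack motion which satisfies \eqref{Griffith} on all of $\R$, where $W$ is given by Proposition~\ref{contraction} for the frozen load $q(\tau,x)=p(t,x)$. Its limits as $\tau\to-\infty$ and $\tau\to+\infty$ are denoted by $z_{\rm in}$ and $z_{\rm out}$. A nonconstant complete solution is called a \textbf{transition}, and its \textbf{loss} is $\mc F(t,z_{\rm in})-\mc F(t,z_{\rm out})$.
\end{defi}

Equation \eqref{R} contains no term for waves arriving from infinity, so a transition is driven by the frozen load alone. To resolve the jumps we parametrise evolutions by time plus crack length, as in \cite{EM}.

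\begin{defi}\label{quas}
A \textbf{quasistatic evolution} is a curve $s\mapsto(\hat t(s),\hat z(s))$, $s\in\R$, together with an open set $O\subset\R$, with the following properties.
\begin{itemize}
\item[(o)] The functions $\hat t$, $-\hat a$, $\hat b$ are nondecreasing and $\hat t(s)+|\hat z(s)|-\ell_0=s$. Moreover $\hat t(s)=s$ for $s\le0$, and $\hat t(+\infty)=+\infty$.
\item[(i)] For every $s\notin O$, the crack $\hat z(s)$ is stable at time $\hat t(s)$.
\item[(ii)] For a.e. $s\notin O$, one has $(\kappa^+-\bar G^+)\hat b'=0$ and $(\kappa^--\bar G^-)\hat a'=0$, the rates being evaluated at $[p(\hat t(s)),\hat z(s)]$.
\item[(iii)] On each component $(s_1,s_2)$ of $O$, the function $\hat t$ equals a constant $t$. The arc $\hat z([s_1,s_2])$ is the closure of the range of a transition at time $t$ with nonnegative loss.
\end{itemize}
\end{defi}

Conditions (i) and (ii) are the static Griffith criterion. We call $J$ the at most countable set of values that $\hat t$ takes on nontrivial intervals; these are the jump times. For $t\notin J$ we write $z(t)=\hat z(\hat t^{-1}(t))$, and we let $\Lambda(t)$ be the sum of the losses of the transitions that occur before $t$.

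\begin{prop}\label{qsbalance}
Every quasistatic evolution satisfies, for $t\in(0,+\infty)\setminus J$,
\begin{equation}\label{qeb}
\mc F(t,z(t))+\Lambda(t)=-\int_0^t\!\!\int_\R p_t(t')\,\bar w[p(t'),z(t')]\d x\d t'.
\end{equation}
If $\hat t\equiv t$ on $[s_1,s_2]$ and $s_1,s_2\notin O$, then $\mc F(t,\hat z(s_2))\le\mc F(t,\hat z(s_1))$.
\end{prop}

\begin{proof}
By (o) the curve is Lipschitz. By \eqref{irwin}, the derivative of $\mc F(\hat t,\hat z)$ is
\[
-\hat t'\int_\R p_t\bar w\d x+(\kappa^+-\bar G^+)\hat b'-(\kappa^--\bar G^-)\hat a'.
\]
The last two terms vanish a.e. outside $O$. Their integral over a component of $O$ is minus the loss of the corresponding transition. Both claims follow by integration, since $\mc F(0,z_0)=0$.
\end{proof}

Jumps are excluded by either of the following conditions.
\begin{itemize}
\item[(K1)] $\mc F(t,\cdot)$ is strictly convex for every $t$.
\item[(K2)] $a_0=-b_0$, $p(t,x)=f(t)p_0(x)$, and $\kappa$ and $p_0$ are even. The function $G_1(b)=\bar G^+[p_0,(-b,b)]$ is positive, and $\phi=\kappa/G_1$ is strictly increasing and unbounded on $[b_0,+\infty)$.
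\end{itemize}
In the symmetric case $G_1(b)=\frac b{4\pi}\big(\int_{-b}^bp_0(x)(b^2-x^2)^{-1/2}\d x\big)^2$. So (K2) holds if $\kappa$ is constant and $p_0\ge0$ is even, nonzero and supported in the initial crack. It also holds if $p_0=1$, $\kappa$ is even, and $\kappa(b)/b$ increases strictly to $+\infty$.

\begin{thm}\label{stablecase}
Under \textnormal{(K1)}, every quasistatic evolution has $J=\emptyset$. Under \textnormal{(K2)}, every quasistatic evolution with $\hat a=-\hat b$ has $J=\emptyset$ and is given by
\begin{equation}\label{explicit}
b(t)=\phi^{-1}\Big(\max\Big\{\phi(b_0),\ \max_{[0,t]}f^2\Big\}\Big).
\end{equation}
\end{thm}

\begin{proof}
Suppose that $[s_1,s_2]$, with $s_1<s_2$, is a maximal interval on which $\hat t\equiv t$. Its endpoints are not in $O$, so $\hat z(s_1)$ is stable, and $\hat z(s_2)$ is strictly larger. Under (K1), stability and strict convexity give $\mc F(t,\hat z(s_2))>\mc F(t,\hat z(s_1))$. Under (K2) the same inequality holds, because $\frac{\d}{\d b}\mc F(t,(-b,b))=2G_1(b)(\phi(b)-f(t)^2)>0$ for $b>\hat b(s_1)$. This contradicts Proposition~\ref{qsbalance}. Hence $J$ and $O$ are empty.

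Assume (K2). By (i) and monotonicity, $b(t)$ is at least the right-hand side of \eqref{explicit}, with equality at $t=0$. On a component of the open set where the inequality is strict, $b$ is constant by (ii). At the left endpoint of that component equality holds, and the right-hand side is nondecreasing. So no such component exists.
\end{proof}

\section{Decay estimates}\label{s3}

Let $(u_\eps,z_\eps)$ be the solution given by Theorem~\ref{exuniq} for $q(\tau,x)=p(\eps\tau,x)$, with $\eps\in(0,1)$. To keep the crack bounded we assume:
\begin{itemize}
\item[(K0)] either $\kappa(x)/|x|\to+\infty$ as $|x|\to+\infty$, or $\inf\kappa>0$ and $p$ vanishes for $x$ outside a bounded set.
\end{itemize}

\begin{prop}\label{bounded}
Assume \textnormal{(H)} and \textnormal{(K0)}. For every $T>0$ there are $L_T>0$ and $v_T<1$ such that $\ell_\eps\le L_T$ and $v_\eps^\pm\le v_T$ on $(-\infty,T/\eps]$, for all $\eps$.
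\end{prop}

\begin{proof}
Let $Q$ bound $|p|$ for $t\le T$. By \eqref{Wbound} and (G1), $G_0^\pm\le2Q^2\ell_\eps$. In view of \eqref{ode}, it is enough to bound the length.

In the first case of (K0), choose $X>\max\{|a_0|,|b_0|\}$ with $\kappa(\pm X)>4Q^2X$. While the crack is contained in $[-X,X]$, a tip close to $\pm X$ has zero speed. Hence neither tip reaches $\pm X$.

In the second case, let $L=\ell_\eps(T/\eps)$ and let $E_*$ be the maximum of $E$ on $[0,T/\eps]$. By \eqref{sob} and $|q_\tau|\le C_T\eps$, the right-hand side of \eqref{eb} is at most $C_TL^{1/4}E_*^{1/2}$. Thus $E_*\le C_TL^{1/2}$, and then $(L-\ell_0)\inf\kappa\le C_TL^{1/2}$.
\end{proof}

The next estimate is the counterpart of the decay estimate of \cite{Riva}. It holds for every crack motion, whether or not Griffith's criterion is satisfied.

\begin{thm}\label{decay}
Let $z$ be a crack motion and $q$ a load. Suppose that $\ell\le L$, $|q|+|q_x|\le Q$ and $|q_\tau|\le\mu\le Q$ for $\tau\le T$. Define
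\[
\mc D(\tau)=\big\|w(\tau)-\bar w[q(\tau),z(\tau)]\big\|_{L^\infty(\R)}+\sum_\pm\big|G_0^\pm(\tau)-\bar G^\pm[q(\tau),z(\tau)]\big|.
\]
There is $C=C(\ell_0,L,Q)$ such that, for all $\tau\le T$,
\begin{equation}\label{mainest}
\mc D(\tau)^4\le C\Big(\mu+\int_{-\infty}^\tau\frac{\dot\ell(\tau')}{(1+\tau-\tau')^2}\d\tau'\Big).
\end{equation}
\end{thm}

\begin{proof}
For $P=(\tau,x)\in\overline{\mc C}$, let $\bar W(P)$ be the value at $x$ of $\bar w[q(\tau),z_P]/h_{z_P}$. Put $e=W-\bar W$ on $\overline{\mc C}$ and $e=0$ elsewhere. This is a bounded function on $\{\tau\le T\}$. For a number $n\ge1$ to be chosen, set
\[
Y(\tau)=\int_{-\infty}^\tau(\dot\ell(\tau')+\mu)\Big(1+\frac{\tau-\tau'}n\Big)^{-2}\d\tau'.
\]
For every $R\ge0$,
\begin{equation}\label{Y}
\ell(\tau)-\ell(\tau-R)+\mu R\le\Big(1+\frac Rn\Big)^2Y(\tau),\qquad Y(\tau-R)\le\Big(1+\frac Rn\Big)^2Y(\tau).
\end{equation}

Fix $P$ and $(r,s)$, and let $R=2L+r+s$. Set $z'=z_{P'}$ if $P'\in\mc C$, and $z'=z(\tau')$ otherwise. In both cases $z(\tau-R)\subset z'\subset z_P\subset z(\tau)$, and
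\[
w(P')=\bar w[q(\tau'),z'](x')+h(P')e(P').
\]
Let $\delta=|z_P|-|z'|$. Since $0\le h_{z_P}^2-h_{z'}^2\le4L\delta$, we have
\[
h_{z_P}-h_{z'}\le\min\{h_{z_P},2\sqrt{L\delta}\}\le Ch_{z_P}^{1/2}\delta^{1/4}.
\]
Also $\|q(\tau)-q(\tau')\|_\infty\le\min\{2Q,\mu R\}\le C(\mu R)^{1/4}$. Therefore \eqref{comp} and \eqref{Y} give
\begin{equation}\label{error}
\big|\bar w[q(\tau),z_P](x')-\bar w[q(\tau'),z'](x')\big|\le Ch_{z_P}(x')^{1/2}(1+R)^{1/2}Y(\tau)^{1/4}.
\end{equation}

By Lemma~\ref{kernel}(ii), $\bar W(P)$ satisfies \eqref{R} with the same kernel $N_P$, with the load $q(\tau,\cdot)$, and with $\bar w[q(\tau),z_P](x')$ in place of $w(P')$. The two terms $F$ differ by at most $\min\{2Q,\mu L\}\le CY(\tau)^{1/4}$. We subtract the two equations and use \eqref{error} with Lemma~\ref{kernel}(i). This yields
\begin{equation}\label{renewal}
|e(P)|\le\iint N_P\,h_{z_P}(x')\,|e(P')|\d r\d s+CY(\tau)^{1/4}.
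\end{equation}

By Lemma~\ref{kernel}(i) and (iii), we can fix $n=n(\ell_0,L)$ so large that
\[
\iint N_P\,h_{z_P}(x')\Big(1+\frac Rn\Big)^{1/2}\d r\d s\le\frac4\pi-1+\frac{\sqrt L}{2n}\iint Rg\d r\d s\le\frac12.
\]
For $\vartheta>0$, let $S$ be the supremum of $|e(P)|/(Y(\tau)^{1/4}+\vartheta)$ over $\{\tau\le T\}$. It is finite. Since $\tau-\tau'\le R$, inequalities \eqref{Y} and \eqref{renewal} imply $S\le S/2+C$. Letting $\vartheta\to0$ we obtain $|e(P)|\le CY(\tau)^{1/4}$.

It remains to replace $z_P$ by $z(\tau)$. Their lengths differ by at most $\ell(\tau)-\ell(\tau-L)\le CY(\tau)$, and $Y$ is bounded. Using \eqref{comp} for the opening, and the Lipschitz dependence of \eqref{irwin} on $z$ for the rates, we get $\mc D\le CY^{1/4}$. Finally, $Y$ is at most $n^2$ times the bracket in \eqref{mainest}.
\end{proof}

\begin{prop}\label{ends}
Let $z$ be a complete solution at time $t$.
\begin{itemize}
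\item[(i)] The cracks $z_{\rm in}$ and $z_{\rm out}$ are stable at time $t$.
\item[(ii)] If $z$ is a transition, then $\bar G^\pm[p(t),z_{\rm in}]=\kappa^\pm$ at one tip at least.
\item[(iii)] $\mc F(t,z_{\rm out})\le\mc F(t,z_{\rm in})$.
\end{itemize}
\end{prop}

\begin{proof}
Write $q=p(t,\cdot)$.

(i) We have $\mu=0$ and $\dot\ell\in L^1(\R)$, so \eqref{mainest} gives $\mc D(\tau)\to0$ as $|\tau|\to+\infty$. If one of the two limit cracks were unstable, then by \eqref{ode} the speed of a tip would have a positive limit. This is impossible for a bounded motion.

(ii) Suppose that both inequalities are strict at $z_{\rm in}$. Then \eqref{ode} shows that $z$ is constant on a half-line; let $(-\infty,\tau_1]$ be the maximal one. By \eqref{mainest}, $\mc D(\tau_1)=0$. Hence $G_0^\pm<\kappa^\pm$ near $\tau_1$, and the tips stay at rest after $\tau_1$, a contradiction.

(iii) Let $z_n(\tau)=z(\max\{\tau,-n\})$ and $q_n=\chi_n(\tau)q$. Here $\chi_n$ is $0$ before $-2n$, is $1$ after $-n$, and is affine in between. We apply \eqref{eb}, after a translation in time, to the weak solution for $z_n$ and $q_n$. By the definition of $I$, we have $E_n(T)-\int qw_n(T)\ge I[q,z(T)]$ for $T>0$. Thus
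\[
I[q,z(T)]+\int_{-n}^T(G_n^+v^++G_n^-v^-)\le-\frac1n\int_{-2n}^{-n}\!\int_\R qw_n.
\]
Up to time $-n$ the crack is fixed and $\mu=O(1/n)$. By \eqref{mainest}, $w_n=\chi_n\bar w[q,z(-n)]+O(n^{-1/4})$ there. So the right-hand side tends to $I[q,z_{\rm in}]$.

By Proposition~\ref{contraction}, the $G_n^\pm$ are equibounded and converge pointwise to $G^\pm$. By \eqref{Griffith}, the integral on the left therefore tends to $\mc K(z(T))-\mc K(z_{\rm in})$. We conclude by letting $T\to+\infty$.
\end{proof}

\section{Quasistatic limit}\label{s4}

Throughout this section (H) and (K0) are in force. We write $z^\eps(t)=z_\eps(t/\eps)$, and define $w^\eps(t,x)$ and $E^\eps(t)$ in the same way.

\subsection{Extraction of convergent subsequences}
The function $s_\eps(\tau)=\eps\tau+\ell_\eps(\tau)-\ell_0$ is an increasing bijection of $\R$. Let $\tau_\eps$ be its inverse, and set
\[
\hat t_\eps(s)=\eps\tau_\eps(s),\qquad\hat z_\eps(s)=z_\eps(\tau_\eps(s)).
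\]
These functions are $1$-Lipschitz. So every sequence $\eps_n\to0$ has a subsequence along which they converge locally uniformly to a curve $(\hat t,\hat z)$. This curve satisfies condition (o) of Definition~\ref{quas}; the property $\hat t(+\infty)=+\infty$ follows from Proposition~\ref{bounded}. We fix such a subsequence.

\begin{lemma}\label{blowup}
Let $s_{\eps_n}(\tau_n)\to s$. Along a subsequence, $z_{\eps_n}(\tau_n+\cdot)$ converges locally uniformly to a complete solution $z$ at time $\hat t(s)$, and the rates $G_0^\pm$ converge as well. The function $S(\tau)=s+\ell(\tau)-\ell(0)$ satisfies
\begin{equation}\label{trace}
s_{\eps_n}(\tau_n+\tau)\to S(\tau),\qquad\hat t(S(\tau))=\hat t(s),\qquad\hat z(S(\tau))=z(\tau).
\end{equation}
\end{lemma}

\begin{proof}
We have $\eps_n\tau_n\to\hat t(s)$. Hence the translated loads converge locally uniformly to $p(\hat t(s),\cdot)$, and they are equibounded on each $(-\infty,T]\times\R$. By Proposition~\ref{bounded}, a subsequence of the translated motions converges to a bounded crack motion. By Proposition~\ref{contraction} the rates converge locally uniformly, so \eqref{ode} passes to the limit. The first relation in \eqref{trace} follows from the definition of $s_\eps$. The other two follow from the convergence of $(\hat t_{\eps_n},\hat z_{\eps_n})$.
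\end{proof}

We call $z$ a \emph{blow-up at $s$}, and $(S(-\infty),S(+\infty))$ its \emph{interval}. The interval is empty exactly when $z$ is constant. Otherwise its closure contains $s$.

\subsection{Characterisation of the limit}
By a diagonal argument we may assume that, for every rational $s$, the whole sequence $z_{\eps_n}(\tau_{\eps_n}(s)+\cdot)$ converges. Let $O$ be the union of the intervals of these countably many blow-ups.

\begin{lemma}\label{components}
The components of $O$ are precisely the intervals of the nonconstant blow-ups, taken along any subsequence and at any point.
\end{lemma}

\begin{proof}
Let $z$ be a nonconstant blow-up with base times $\tau_n$, and let $s^*$ be a rational number in its interval. Choose $\tau^1<\tau^2$ with $S(\tau^1)<s^*<S(\tau^2)$. By \eqref{trace}, for large $n$,
\[
\tau_n+\tau^1<\tau_{\eps_n}(s^*)<\tau_n+\tau^2.
\]
Along a further subsequence $\tau_{\eps_n}(s^*)-\tau_n$ converges. So $z$ is a time translate of the blow-up chosen at $s^*$, and the two have the same interval. Thus the interval of $z$ is one of those that form $O$. If two such intervals meet, they contain a common rational number, and hence they coincide.
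\end{proof}

\begin{prop}\label{limitqs}
The curve $(\hat t,\hat z)$, with the set $O$, is a quasistatic evolution.
\end{prop}

\begin{proof}
Condition (iii) follows from Lemma~\ref{components}, \eqref{trace} and Proposition~\ref{ends}(iii).

Let $s\notin O$ and take a blow-up at $s$. Either it is constant, or $s$ is an endpoint of its interval. In both cases $\hat z(s)$ equals $z_{\rm in}$ or $z_{\rm out}$. It is stable by Proposition~\ref{ends}(i), which proves (i).

Now let $s\notin O$ be none of the countably many endpoints of the components of $O$, and suppose that $\hat b'(s)>0$. Then $\hat b$ is nonconstant in every neighbourhood of $s$. So, along a subsequence, there are times $\tau_n$ with $s_{\eps_n}(\tau_n)\to s$ and $\dot b_{\eps_n}(\tau_n)>0$. At those times $G_0^+>\kappa^+$, by \eqref{ode}. The corresponding blow-up is constant by Lemma~\ref{components}, so its rates are the static ones. Passing to the limit gives $\bar G^+[p(\hat t(s)),\hat z(s)]\ge\kappa(\hat b(s))$, and equality holds by (i). The left tip is treated in the same way. This proves (ii).
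\end{proof}

\subsection{The main result}

\begin{thm}\label{main}
Let $\kappa$ be positive and locally Lipschitz, and assume \textnormal{(H)} and \textnormal{(K0)}. Consider the solutions of the undamped problem \eqref{problem} coupled with Griffith's criterion \eqref{Griffith}. For every $T>0$,
\begin{equation}\label{rate}
\int_0^T\big\|w^\eps(t)-\bar w[p(t),z^\eps(t)]\big\|_{L^\infty(\R)}^4\d t\le C_T\,\eps.
\end{equation}
Every sequence $\eps_n\to0$ has a subsequence along which $(\hat t_{\eps_n},\hat z_{\eps_n})$ converges locally uniformly to a quasistatic evolution. For every $t>0$ outside its jump set $J$:
\begin{itemize}
\item[(a)] $z^{\eps_n}(t)\to z(t)$;
\item[(b)] $w^{\eps_n}(t,\cdot)\to\bar w[p(t),z(t)]$ uniformly on $\R$;
\item[(c)] $E^{\eps_n}(t)\to\frac12\int_\HH|\nabla\bar u(t)|^2+\Lambda(t)$, where $\bar u(t)$ is the static displacement for $p(t)$ and $z(t)$.
\end{itemize}
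Under \textnormal{(K1)} the limit has no jumps. Under \textnormal{(K2)} no subsequence is needed, and $b^\eps=-a^\eps$ converges locally uniformly to the function \eqref{explicit}.
\end{thm}

\begin{proof}
We integrate \eqref{mainest}, with $\mu=C_T\eps$, over $0<\tau<T/\eps$. By Fubini's theorem and Proposition~\ref{bounded} the result is bounded independently of $\eps$. Changing variables gives \eqref{rate}. The convergence of the curves is Proposition~\ref{limitqs}.

Let $t\notin J$. The numbers $s_{\eps_n}(t/\eps_n)$ are bounded, and each of their limit points $s$ satisfies $\hat t(s)=t$. There is only one such $s$, which proves (a).

Take $\delta>0$ with $t-\delta\notin J$. At $\tau=t/\eps$, the bracket in \eqref{mainest} is at most
\[
C\eps+|z^\eps(t)|-|z^\eps(t-\delta)|+L_t(1+\delta/\eps)^{-2}.
\]
Along the subsequence this tends to $|z(t)|-|z(t-\delta)|$, which vanishes as $\delta\to0$. Together with (a) and \eqref{comp}, this proves (b).

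By \eqref{eb} and \eqref{Griffith},
\[
E^\eps(t)=\int_\R p(t)w^\eps(t)\d x-\mc K(z^\eps(t))-\int_0^t\!\!\int_\R p_tw^\eps.
\]
We pass to the limit using (a), (b) and dominated convergence, and then apply \eqref{qeb}. Writing $I=I[p(t),z(t)]$, we find the limit $-2I-\mc K+\mc F+\Lambda=-I+\Lambda(t)$. Since $-I=\frac12\int_\HH|\nabla\bar u(t)|^2$, this is (c).

The statement under (K1) is Theorem~\ref{stablecase}. Under (K2) the dynamic solutions are symmetric, by the uniqueness in Theorem~\ref{exuniq}. So Theorem~\ref{stablecase} identifies every limit with \eqref{explicit}. The convergence is locally uniform because the functions $b^\eps$ are monotone and their limit is continuous.
\end{proof}

\begin{rmk}
By (b), the opening retains no oscillation in the limit. By (c), the body nevertheless contains the extra energy $\Lambda(t)$, which is the energy of the waves emitted during the transitions. By Proposition~\ref{ends}(ii), a transition can start only when a tip has reached Griffith's threshold. The limit therefore never jumps from a strictly stable crack, as evolutions based on global minimisation may do.
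\end{rmk}

\section{Conclusions}

For a straight antiplane crack in an infinite body, the quasistatic Griffith criterion follows from elastodynamics with no dissipation other than fracture itself. In the undamped peeling test of \cite{LN} the waves are trapped and keep acting on the front. Here the amplitude that returns to the crack, measured by $W$, is reduced at each step by a factor of at most $4/\pi-1$. This is enough to carry out the scheme of \cite{Riva} without friction.

The result has definite limits. We have proved uniqueness of the limit only under (K2). In general it requires a classification of the transitions that leave a critical crack. For several collinear cracks the terms $A_\xi w$ and $B_\eta w$ in \eqref{rectid} no longer vanish, and our proof of the contraction does not apply. In-plane elasticity, curved paths and bounded bodies are also outside the scope of the argument.

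\end{document}
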